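\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\def\g{\mathbf{g}}
\def\m{\mathbf{m}}
\def\hs{\slashed{h}}
\def\nabs{\slashed{\nabla}}
\def\Des{\slashed{\Delta}}
\def\cc{\mathsf{c}}
\def\ee{\mathfrak{e}}
\def\dd{\mathsf{d}}
\def\pr{\partial}
\def\ps{\partial_\sigma}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\ka{\kappa}
\def\om{\omega}
\def\Th{\Theta}
\def\vphi{\varphi}
\def\les{\lesssim}
\def\RRR{\mathbb{R}}
\def\SSS{\mathbb{S}}
\def\AAA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\II{\mathcal{I}}
\def\JJ{\mathcal{J}}
\def\NN{\mathcal{N}}
\def\TT{\mathcal{T}}
\def\CC{\mathscr{C}}
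\def\Gc{\check{G}}
\def\Pc{\check{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdiv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\title{Global stability of Minkowski spacetime without decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that Minkowski spacetime is globally stable under vacuum perturbations that are small in a scale-invariant $H^3\times H^2$ norm on each dyadic annulus, with no summability over the annuli. The data need not be maximal, and the metric need not converge at spatial infinity. The development is causally geodesically complete and stays uniformly close to the Minkowski metric in global wave coordinates. This settles the pointwise borderline case, in which only exterior stability was known and instability had been conjectured. The main difficulties are that the light cone drifts from its Minkowskian position at a linear rate, and that the rescaled first derivatives of the metric may be unbounded near it. We flatten a single null hypersurface and prove a hierarchy of energy estimates in similarity variables, weighted by the distance to that hypersurface.
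\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem for the Einstein vacuum equations}
We study four-dimensional Lorentzian manifolds $(\mathcal M,\g)$ satisfying
\begin{equation}\label{EVE}
\mathbf{Ric}(\g)=0.
\end{equation}
A vacuum initial data set consists of a Riemannian metric $g$ and a symmetric two-tensor $k$ subject to the constraints
\[
\mathrm{Scal}_g=|k|^2-(\tr k)^2,\qquad \sdiv k=d\tr k.
\]
In this paper the data are always smooth and defined on $\RRR^3$. They are called maximal if $\tr k=0$. By \cite{cb,cbg}, each data set has a unique maximal globally hyperbolic development. The Euclidean data $(e,0)$ develop into Minkowski spacetime $(\RRR^{1+3},\m)$.

The problem is invariant under the scaling
\begin{equation}\label{scaling}
(g,k)\longmapsto\big(g(\la\,\cdot),\,\la k(\la\,\cdot)\big),\qquad \la>0.
\end{equation}
We ask whether smallness at each scale separately, with no decay as the scale increases, is enough for global stability.

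\subsection{Previous works}
Christodoulou--Klainerman \cite{CK} proved the stability of Minkowski spacetime for strongly asymptotically flat data. Klainerman--Nicol\`o \cite{KN} treated the exterior region with a double null foliation. Lindblad--Rodnianski \cite{LR} found a proof in wave coordinates, and further proofs in wave gauges are due to Hintz--Vasy \cite{HV} and Keir \cite{Keir}.

The decay required of $g-e$ was lowered to the rate $|x|^{-1/2}$ by Bieri \cite{Bieri}, and to any negative power of $|x|$ by Shen \cite{Shen23}. Luk--Oh--Warnick \cite{LOW} reached the same range in a Newman--Unti gauge. At the endpoint, where the power is zero, Shen first proved exterior stability \cite{Shen24}. He then proved global stability \cite{Shen26} when the perturbation is in addition square summable over dyadic scales. This last theorem is the closest to ours. In spherical symmetry, related results for the Einstein--scalar field system are due to Luk--Oh--Yang \cite{LOY} and Shen--Wan \cite{SWsph}. See \cite{Survey} for a survey.

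Shen--Wan \cite{SWdata} constructed square summable endpoint data. Chen--Klainerman \cite{ChenKl} constructed endpoint data that do not decay at all, by integrating the constraints outward from a sphere, which may be taken to be Minkowskian. They conjectured that such data are unstable \cite[Section~1.1, footnote~4]{ChenKl}. The stability of the interior region for these data is stated as an open problem in \cite[Remark~1.12]{Shen26}.

\subsection{Initial data and comparison with earlier results}
Following \cite{Shen26}, we measure decay by a parameter $s$ and regularity by a parameter $q$. For $s<3$, the two smallness conditions used there are
\begin{align}
\sum_{j\le q+1}\int\langle x\rangle^{s-4+2j}|\pr^j(g-e)|^2\,dx+\sum_{j\le q}\int\langle x\rangle^{s-2+2j}|\pr^jk|^2\,dx&\le\ep_0^2,\label{intcond}\\
\sum_{j\le q+1}\sup\,\langle x\rangle^{\frac{s-1}2+j}|\pr^j(g-e)|+\sum_{j\le q}\sup\,\langle x\rangle^{\frac{s+1}2+j}|\pr^jk|&\le\ep_0.\label{ptcond}
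\end{align}
The known results at $s=1$ are the following. In both, $\ep_0$ is sufficiently small.

\begin{thm}[Shen \cite{Shen24}]
If \eqref{ptcond} holds with $(s,q)=(1,3)$ outside a compact set, then the future development of that exterior region has a double null foliation with complete outgoing leaves.
\end{thm}

\begin{thm}[Shen \cite{Shen26}]\label{Shenthm}
If the data are maximal and satisfy both \eqref{intcond} and \eqref{ptcond} with $(s,q)=(1,2)$, then the development is future causally geodesically complete and has a global maximal-null foliation.
\end{thm}

We use a weaker measure of size.

\begin{df}
The \emph{size of $(g,k)$ at scale} $\la>0$ is the number $\NN(\la)\ge0$ given by
\[
\NN(\la)^2:=\int_{\la<|x|<2\la}\Big(\sum_{j\le3}|x|^{2j}|\pr^j(g-e)|^2+\sum_{j\le2}|x|^{2j+2}|\pr^jk|^2\Big)\frac{dx}{|x|^3}.
\]
\end{df}

\begin{rk}\label{compare}
The quantity $\sup_\la\NN(\la)$ is invariant under \eqref{scaling}. With $(s,q)=(1,2)$, either one of \eqref{intcond} and \eqref{ptcond} implies $\sup_\la\NN(\la)\les\ep_0$. This is immediate, except that for \eqref{intcond} and $\la\le1$ one uses $H^2\subset L^\infty$ on a ball. Condition \eqref{intcond} also forces $\sum_{j\ge0}\NN(2^j)^2\les\ep_0^2$.

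The table below places our result among the earlier ones, with $s$ and $q$ as listed in \cite{Shen26}.
\begin{center}\upshape
\begin{tabular}{lcccc}
\hline
Reference & $s$ & $q$ & $\NN(2^j)$ as $j\to\infty$ & Region\\
\hline
Christodoulou--Klainerman \cite{CK} & $4$ & $3$ & geometric decay & Global\\
Bieri \cite{Bieri} & $2$ & $2$ & geometric decay & Global\\
Shen \cite{Shen23} & $(1,2]$ & $2$ & geometric decay & Global\\
Luk--Oh--Warnick \cite{LOW} & $>1$ & $29$ & geometric decay & Global\\
Shen \cite{Shen24} & $1$ & $3$ & uniformly small & Exterior\\
Shen \cite{Shen26} & $1$ & $2$ & square summable & Global\\
This paper & $1$ & $2$ & uniformly small & Global\\
\hline
\end{tabular}
\end{center}
\end{rk}

\subsection{Main results}
Here is a short form of the main theorem. The full version is Theorem~\ref{mainth}.

\begin{thm}[Global stability without decay]\label{introthm}
Let $(\RRR^3,g,k)$ be a smooth vacuum initial data set with
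\begin{equation}\label{small}
\sup_{\la>0}\NN(\la)\le\ep_0.
\end{equation}
For $\ep_0$ below a universal constant, the maximal globally hyperbolic development is future and past causally geodesically complete. It is covered by wave coordinates ranging over $\RRR^{1+3}$, in which $|\g-\m|\les\ep_0$. If moreover $\NN(\la)\to0$ as $\la\to\infty$, at any rate, then $\g-\m\to0$ as $|x^0|+|x|\to\infty$.
\end{thm}

\begin{rk}
By Remark~\ref{compare}, the completeness statement of Theorem~\ref{Shenthm} holds without maximality and under either one of its two smallness conditions. In particular \eqref{ptcond} with $(s,q)=(1,2)$ suffices, which answers the question in \cite[Remark~1.12]{Shen26}. For data that are small on all of $\RRR^3$, the instability conjectured in \cite{ChenKl} therefore occurs neither as geodesic incompleteness nor as growth of the metric perturbation. Our gauge differs from that of \cite{Shen26}, and we make no claim about maximal-null foliations.
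\end{rk}

Uniform smallness in \eqref{small} cannot be relaxed to any growth, however slow.

\begin{thm}[Sharpness]
Let $W\ge1$ be a function with $W(\la)\to\infty$ as $\la\to\infty$. For every $\ep_0>0$ there are smooth complete vacuum data on $\RRR^3$ with $\NN\le\ep_0W$ whose development is future null geodesically incomplete.
\end{thm}
\begin{proof}
This is the rescaling argument of \cite[Theorem~1.11]{Shen26}. As there, fix asymptotically flat data on $\RRR^3$ whose development contains a trapped surface \cite{BOM}, in coordinates with $g(0)=e$. The development is null incomplete by Penrose's theorem \cite{Penrose}. The size $\NN_1$ of these data is bounded and tends to zero as $\la\to0$. Dilating the data by $\Lambda$ preserves incompleteness and gives the size $\NN_1(\la/\Lambda)$. Finally, $\sup_\la\NN_1(\la/\Lambda)/W(\la)\to0$ as $\Lambda\to\infty$.
\end{proof}

\subsection{Outline of the proof}

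\subsubsection{Energy estimates in similarity variables}
We estimate $h=\g-\m$ in wave coordinates. For data that do not decay, the energy of $h$ in $\{|x|\le4t\}$ has size $\ep_0^2t$. After division by $t$, it satisfies a damped inequality in the time $\tau=\log t$. An error term with coefficient $\ep/t$ diverges logarithmically in a critically weighted estimate, but here it only changes the damping rate by $O(\ep)$. It is therefore enough to bound the nonlinear terms on unit intervals of $\tau$, and nothing is summed over the scales of the data. Subcritical weights were used for a similar purpose in the exterior region in \cite{Shen24}.

\subsubsection{The light cone}
The outgoing light cone may lie at distance $\ep t$ from $\{|x|=t\}$. We choose one outgoing null hypersurface $\CC$ and flatten it to $\{\si=0\}$, as is done for shock fronts \cite{Majda}. We then commute with the vector fields of Klainerman \cite{Kl85} in the flattened coordinates. This requires $\CC$ to be one derivative smoother than the metric. The extra derivative comes from the Raychaudhuri equation, by the mechanism of \cite{CK,KR}. Regularity tangential to a null hypersurface is also central in \cite{LuRo}, and in the self-similar setting in \cite{RSR}.

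\subsubsection{The weak null term}
Let $\hs$ denote the components of $h$ tangent to the level sets of $\si$. As Lindblad--Rodnianski \cite{LR} discovered, the only quadratic term without null structure is $(\ps\hs)^2$, and it is absent from the equation for $\hs$. In our setting $\ps\hs$ is only bounded by a small negative power of $|\si|$, and two further ingredients are needed.

The first is an estimate for the wave equation with the degenerate weight $|\si|^a$, $0<a<\frac12$, on both sides of $\CC$ (Proposition~\ref{weighted}). We prove it by splitting the source dyadically in $|\si|$ and combining two multiplier estimates, each with a ghost weight in the sense of Alinhac \cite{Alinhac}. It controls all components of $h$.

The second is a cancellation in the equation for $\hs$ (Proposition~\ref{maineq}). The transversal derivatives of the other components enter only with coefficients that vanish on $\CC$. This has to hold exactly, since cubic terms decay no faster than quadratic ones. It lets us estimate $\hs$ with no weight.

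\subsection{Structure of the paper}
Section~\ref{secpre} derives the equations in coordinates adapted to $\CC$. Section~\ref{secmain} reduces the main theorem to four intermediate results. Section~\ref{secboot} draws the consequences of the bootstrap assumption and bounds the nonlinear errors. The linear estimates are proved in Section~\ref{seclin}. They are applied to the metric in Section~\ref{secmetric}, and the cone is estimated in Section~\ref{seccone}. Section~\ref{secgeo} treats causal geodesics.

\section{Preliminaries}\label{secpre}

\subsection{Wave coordinates}\label{ssecwave}
We use coordinates $x^\mu$ with $\Box_\g x^\mu=0$ and set $h_{\mu\nu}=\g_{\mu\nu}-\m_{\mu\nu}$. On $\{x^0=0\}$ we prescribe
\[
\g_{00}=-1,\qquad\g_{0i}=0,\qquad\g_{ij}=g_{ij},\qquad\pr_0\g_{ij}=-2k_{ij},
\]
and determine $\pr_0\g_{0\mu}$ from the gauge condition. This prescription commutes with \eqref{scaling}. Equation \eqref{EVE} reduces to a system $\g^{\alpha\beta}\pr_\alpha\pr_\beta h=F(h)(\pr h,\pr h)$, for which we use the following classical facts \cite{cb,HKM}.
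\begin{itemize}
\item Solutions are unique in domains of dependence. They satisfy \eqref{EVE} and the gauge condition there if the data satisfy the constraints.
\item For $j\ge3$, data that are small in $H^j\times H^{j-1}$ have a solution on any given bounded time interval. Its derivatives of order at most $j$ are bounded in $L^\infty L^2$ by a constant times the norm of the data. It is smooth if the data are smooth.
\item A smooth solution can be continued as long as $h$ is small and $\pr h$ is bounded.
\end{itemize}

Put $t=1+x^0$, $\tau=\log t$, and
\[
D_\mu:=t\frac{\pr}{\pr x^\mu},\qquad P:=t^2\Box_\g,\qquad
\Gamma_{\mu\alpha\beta}:=\tfrac12(D_\alpha h_{\mu\beta}+D_\beta h_{\mu\alpha}-D_\mu h_{\alpha\beta}).
\]
All operators act on the components $h_{\mu\nu}$ as on scalar functions. We identify a vector field with its components in the frame $D_\mu$, and raise these indices with $\g^{\mu\nu}$.

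\begin{lem}
For a vacuum metric in wave coordinates,
\begin{align}
\g^{\alpha\beta}\Gamma_{\mu\alpha\beta}&=0,\label{gauge}\\
Ph_{\mu\nu}&=2\g^{\alpha\alpha'}\g^{\beta\beta'}\big(D_\alpha h_{\mu\beta}D_{\alpha'}h_{\nu\beta'}-\Gamma_{\mu\alpha\beta}\Gamma_{\nu\alpha'\beta'}\big).\label{reduced}
\end{align}
\end{lem}
\begin{proof}
The first identity is $\Box_\g x^\mu=0$. Bochner's formula gives $\Box_\g\g^{\mu\nu}=2\langle\nabla^2x^\mu,\nabla^2x^\nu\rangle$, and the Hessians of the coordinates are minus the Christoffel symbols. Differentiating the inverse of the matrix $\g^{\mu\nu}$ twice gives \eqref{reduced}.
\end{proof}

\subsection{Geometric set-up}
Let $\CC$ be the outgoing null hypersurface issuing from $\{t=1,\ |x|=1\}$. We work on time intervals where $h$ is small and $\CC$ is a smooth graph
\[
\CC=\{|x|=t(1+\rho(\tau,\om))\},\qquad\om=x/|x|,
\]
with $\rho$ small in $C^1$. Fix a cutoff $0\le\zeta\le1$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac38,\frac38)$. Define coordinates $(\tau,y)$ by
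\[
x=t\big(r+\zeta(\si/2)\rho(\tau,\om)\big)\om,\qquad y=r\om,\qquad\si=r-1.
\]
Then $\CC=\{\si=0\}$, and $y=x/t$ for $|\si|\ge\frac34$. We call $\{|\si|\le\frac12\}$ the \emph{collar}. We write $S$ for a sphere of constant $(\tau,\si)$ in the collar, with the unit round metric, gradient $\nabs$ and Laplacian $\Des$.

From now on $\pr$ stands for $(\pr_\tau,\pr_y)$. Let $\Omega_i$ be the rotation fields in $y$, and set
\[
n:=\pr_\tau-y\cdot\pr_y,\qquad R:=\si\ps,\qquad
Y\in\{\pr_\tau,\Omega_i\},\qquad Z\in\{\pr_\tau,\ \Omega_i,\ \pr_{y^i}+y^in\}.
\]
The fields $Z$ are the scaling, rotations and boosts of the coordinates $(t,ty)$. They span all directions away from $\CC$. In the collar, $\{Z\}$ and $\{Y,R\}$ generate the same module over the smooth functions of $y$, and we use either family in estimates there. The symbol $Z^jf$ denotes the array of all $j$-fold derivatives, and $Z^{\le j}f$ includes the lower orders. We label the four fields $Y$ as $Y_a$, with $Y_\tau=\pr_\tau$. They commute with $\ps$.

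In the collar, define
\[
\ell_\mu:=D_\mu\si,\qquad G:=\g^{\mu\nu}\ell_\mu\ell_\nu,\qquad T_a^\mu:=t^{-1}Y_ax^\mu,\qquad\Pi_{ab}^{\mu\nu}:=T_a^\mu T_b^\nu.
\]
Thus $T_a$ is the component vector of $Y_a$, and $\ell_\mu T_a^\mu=0$. Explicitly,
\begin{equation}\label{ell}
\ell_0=-(r+\rho+\pr_\tau\rho),\qquad\ell_i=\om_i-(r+\rho)^{-1}\nabs_i\rho.
\end{equation}
Both $\ell$ and $\Pi$ are smooth functions of $(y,\rho,Y\rho)$. Since $\CC$ is null, $G=0$ on $\{\si=0\}$. The \emph{tangential components} of $h$ are
\[
\hs_{ab}:=h(T_a,T_b)=h\cdot\Pi_{ab}.
\]

\subsection{Schematic notation}
\begin{df}
Let $w:=(h,\rho,Y\rho)$, where the last two entries are only used on $\{|\si|\le\frac34\}$. We write $\cc$ for any smooth function of $(y,w)$, $\cc_0$ for any smooth function of $y$, and $\Th$ for any finite sum of terms $\cc\,Z^{\le1}w$. A product of such symbols stands for a finite sum of products. For a coefficient or operator $X$, we denote by $X_0$ its value when $w\equiv0$, and put $\check X:=X-X_0$.
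\end{df}

Since $D_\mu=\cc\,\pr$ and $\Box_\g$ has no first-order part in wave coordinates, we have in the coordinates $(\tau,y)$
\[
P=A^{\alpha\beta}\pr_\alpha\pr_\beta+B^\alpha\pr_\alpha,\qquad\check A=\cc\,w,\qquad\check B=\Th,\qquad P_0=-n^2+n+\Delta_y.
\]
In the collar we write, with $\phi_\si=\ps\phi$,
\begin{align}
A(d\phi,d\phi)&=G\phi_\si^2+2\phi_\si L\phi+Q^{ab}Y_a\phi\,Y_b\phi,\qquad L=L^aY_a,\label{Adec}\\
P&=G\ps^2+2L\ps+Q^{ab}Y_aY_b+B^\si\ps+B^aY_a.\label{Pdec}
\end{align}
Here $L^a$ and $Q^{ab}=Q^{ba}$ are of type $\cc$. To fix them, expand a vector $v$ tangent to $\SSS^2$ as $\sum_i\langle v,\Omega_i\rangle\Omega_i$. Note that $\ell^\sharp:=\ell^\mu D_\mu=L+G\ps$. The flat operator is
\begin{equation}\label{P0}
P_0=(1-r^2)\ps^2+2r\pr_\tau\ps-\pr_\tau^2+r^{-2}\Des+(2r^{-1}-2r)\ps+\pr_\tau.
\end{equation}
It is $t^2$ times the flat wave operator in the coordinates $(t,ty)$, so
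\begin{equation}\label{flatcomm}
P_0Y=YP_0,\qquad P_0Z=(Z+\cc_0)P_0.
\end{equation}

\subsection{Main equations}
\begin{prop}\label{maineq}
In the collar,
\begin{align}
Ph&=\cc\,\ps\hs\,\ps\hs+\Th\,\ps h+\Th\Th+\cc\,G\,\ps h\,\ps h,\label{eqh}\\
P\hs&=h\cdot P\Pi+\Th\,\ps\hs+(\cc+\Th)Y^{\le1}h+\cc\,(Y^{\le1}G)\,\ps h+\cc\,G\,\ps h\,\ps h,\label{eqhs}\\
\ps\Gc&=\cc\,w+\cc\,Y\hs+\cc\,h\,Y^2\rho+\cc\,G\,\pr h.\label{eqG}
\end{align}
\end{prop}
\begin{proof}
Put $\pi=\ps h$ and $\bar D_\mu=D_\mu-\ell_\mu\ps=\cc\,Y$. Let $\bar\Gamma$ be defined like $\Gamma$, with $\bar D$ in place of $D$. Then
\[
\Gamma_{\mu\alpha\beta}=\tfrac12(\ell_\alpha\pi_{\mu\beta}+\ell_\beta\pi_{\mu\alpha}-\ell_\mu\pi_{\alpha\beta})+\bar\Gamma_{\mu\alpha\beta},
\]
and \eqref{gauge} becomes
\begin{equation}\label{gauge2}
\pi_{\mu\nu}\ell^\nu=\tfrac12\ell_\mu\tr\pi+\cc\,Yh.
\end{equation}
The product rule gives
\begin{equation}\label{tangential}
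\pi(T_a,T_b)=\ps\hs_{ab}+\cc\,h,\qquad(Yh)(T_a,T_b)=Y\hs_{ab}+\cc\,h+\cc\,h\,Y^2\rho.
\end{equation}

\paragraph{Step 1. The equation for $h$.}
The part of \eqref{reduced} that is quadratic in $\pi$ equals
\begin{equation}\label{pipi}
G(\pi^2)_{\mu\nu}-(\pi\ell)_\mu(\pi\ell)_\nu+\ell_\mu(\pi^2\ell)_\nu+\ell_\nu(\pi^2\ell)_\mu-\tfrac12\ell_\mu\ell_\nu\tr(\pi^2).
\end{equation}
The other parts have the form $\cc\,Yh\,\pi+\cc\,Yh\,Yh$. Modulo such terms and $\cc\,G\pi\pi$, identity \eqref{gauge2} reduces \eqref{pipi} to $-\frac12\ell_\mu\ell_\nu\mathcal P(\pi,\pi)$, where
\[
\mathcal P(\pi,\pi'):=\tr(\pi\pi')-\tfrac12\tr\pi\tr\pi'.
\]
Let $\bar\pi$ be $\pi$ composed in both arguments with the projection $V\mapsto V-\ell(V)\ps$. Then $\bar\pi=\cc\,\ps\hs+\cc\,h$, and $\pi-\bar\pi=\ell\otimes\xi+\xi\otimes\ell$ with $\xi=\cc\,\pi$. We have $\mathcal P(\pi,\pi-\bar\pi)=\cc\,Yh\,\pi$ by \eqref{gauge2}, and $\mathcal P(\pi-\bar\pi,\pi-\bar\pi)=2G\xi^\mu\xi_\mu$. Hence $\mathcal P(\pi,\pi)$ may be replaced by $\mathcal P(\bar\pi,\bar\pi)$, which proves \eqref{eqh}.

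\paragraph{Step 2. The equation for $\hs$.}
We have
\[
P\hs_{ab}=h\cdot P\Pi_{ab}+(Ph)(T_a,T_b)+2\pi\cdot\ell^\sharp(\Pi_{ab})+(\cc+\Th)Yh.
\]
By \eqref{gauge2}, the contraction of \eqref{pipi} with $\Pi_{ab}$ is $\cc\,G\pi\pi+\cc\,Yh\,Yh$. Using $\bar D_\alpha h_{\nu\beta}=\bar\Gamma_{\nu\alpha\beta}+\bar\Gamma_{\beta\alpha\nu}$, we find that the terms linear in $\pi$ add up to
\[
2\pi(T_a,V_b)+2\pi(V_a,T_b),\qquad V_b^\nu:=\ell^\sharp(T_b^\nu)+\g^{\nu\mu}\bar\Gamma_{\mu\alpha\beta}\ell^\alpha T_b^\beta.
\]
When $w\equiv0$, we have $L=r\pr_\tau$ and $T_b$ is independent of $\tau$. Therefore $V_b=\Th+\cc\,G$.

To compute the transversal part of $V_b$, use $\ell_\nu T_b^\nu=0$ and $D_\beta\ell_\nu-D_\nu\ell_\beta=\de_\beta^0\ell_\nu-\de_\nu^0\ell_\beta$. They give
\[
\ell_\nu V_b^\nu=-\ell^\beta Y_b\ell_\beta+T_b^0G+\tfrac12(Y_bh)(\ell^\sharp,\ell^\sharp)=-\tfrac12Y_bG+T_b^0G.
\]
Thus $V_b=(\Th+\cc\,G)T+\cc\,(Y^{\le1}G)\ps$. With \eqref{tangential}, this proves \eqref{eqhs}.

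\paragraph{Step 3. The equation for $G$.}
Contract \eqref{gauge} with $L^\mu$, and expand $\g^{\alpha\beta}$ by \eqref{Adec}. The two terms $(Lh)(\ps,L)$ cancel, leaving
\begin{equation}\label{piLL}
\pi(L,L)=\tfrac12Q^{ab}(Lh)(T_a,T_b)-Q^{ab}(Y_ah)(T_b,L)+\cc\,G\,\pr h.
\end{equation}
Moreover $\ps G=-\pi(\ell^\sharp,\ell^\sharp)+2\ell^\mu\ps\ell_\mu$, and the last term is $\ps G_0+\cc\,w$ by \eqref{ell}. Now \eqref{eqG} follows from \eqref{tangential}.
\end{proof}

\section{Main theorem}\label{secmain}
Fix $0<\de\le10^{-3}$. Implicit constants depend only on $\de$. To keep track of any decay the data may have, we borrow the frequency envelopes of Tao \cite{Tao}. A similar weight is used in \cite{SWsph}.

\begin{df}
An \emph{envelope} is a function $\ee:(0,\infty)\to(0,1]$ such that
\[
\ee(\la')\le\max(\la/\la',\la'/\la)^{\de/4}\,\ee(\la)\qquad\text{for all }\la,\la'>0.
\]
Data with $\NN\le\ep_0\ee$ are \emph{normalized} if $\|(g-e,k)\|_{C^{10}(|x|\le100)}\les\ep_0\ee(1)$.
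\end{df}
The main case is $\ee\equiv1$.

\begin{rk}\label{normalization}
Smooth data with $\NN\le\ep_0\ee$ become normalized, with envelope $\ee(\la\,\cdot)$, after the rescaling \eqref{scaling} with any sufficiently small $\la$. Indeed, the $C^{10}$ norm of the rescaled perturbation is $|g(0)-e|+O(\la)\les\NN(\la)+O(\la)$, while $\ee(\la)\ge\ee(1)\la^{\de/4}$. Only the threshold for $\la$ depends on higher derivatives of the data.
\end{rk}

\subsection{Main norms}
We work on $\{0\le\tau\le\tau_*,\ r\le4\}$ with $\tau_*\ge1$. A \emph{slab} is the part of this region over a unit interval $[\tau,\tau+1]\subset[0,\tau_*]$. With $t=\exp\tau$, the energy and bulk norms are
\[
\|f\|_\EE:=\sup_\tau\ee(t)^{-1}\|f(\tau)\|_{L^2(dy)},\qquad
\|f\|_\BB:=\sup_\tau\ee(t)^{-1}\|f\|_{L^2([\tau,\tau+1];L^2(dy))}.
\]
Clearly $\|f\|_\BB\les\|f\|_\EE$. For dyadic $\la\le2$, let $\AAA_\la=\{\la<|\si|\le2\la\}$ and
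\[
\|f\|_{\EE^a}:=\sup_\la\la^a\|\mathbf 1_{\AAA_\la}f\|_\EE,\qquad
\|f\|_{\BB^a}:=\sup_\la\la^a\|\mathbf 1_{\AAA_\la}f\|_\BB.
\]
Norms of expressions involving $\ps$ or $\hs$ are taken over the collar. For functions on $\CC$, put
\[
\|f\|_{(j)}:=\sup_\tau\ee(t)^{-1}\|f\|_{H^j([\tau,\tau+1]\times\SSS^2)}.
\]
Higher transversal derivatives are measured by
\[
\DD_\alpha[u]:=\big\||\si|^{\frac32+\alpha}\ps^3u\big\|_\EE+\big\||\si|^{\frac12+\alpha+\de}\ps^2Yu\big\|_\EE.
\]
The norms of the metric, of its tangential part and of the cone are
\begin{align*}
\HH&:=\|\pr Z^{\le2}h\|_{\EE^{3\de}}+\|Z^{\le3}h\|_{\BB^{3\de-1/2}}+\|Z^{\le3}h\|_\EE+\DD_{5\de}[h],\\
\TT&:=\|\ps Y^{\le2}\hs\|_\EE+\|Y^{\le3}\hs\|_{\BB^{-1/2}}+\DD_\de[\hs],\\
\FF&:=\|\rho\|_{(4)}.
\end{align*}
For smooth $h$ and $\rho$ they are finite and continuous in $\tau_*$.

\subsection{Statement of the main theorem}
\begin{thm}\label{mainth}
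Let $(\RRR^3,g,k)$ be smooth vacuum data with $\NN\le\ep_0\ee$ for some envelope $\ee$. If $\ep_0$ is small enough in terms of $\de$, the solution in wave coordinates exists on $\RRR^{1+3}$. It is the maximal globally hyperbolic development, it is causally geodesically complete, and
\begin{equation}\label{final}
|\g-\m|\les\ep_0\,\ee(|x^0|+|x|)
\end{equation}
away from the origin. For normalized data, $\CC$ is a smooth graph for all $t\ge1$, and $\HH+\TT+\FF\les\ep_0$ for all $\tau_*$. In that case we also have
\begin{equation}\label{finalder}
\Big|\frac{\pr\g}{\pr x^\mu}\Big|\les\ep_0\,\frac{\ee(t+|x|)}{t+|x|}\big(1+|\si|^{-7\de}\big),\qquad t\ge1.
\end{equation}
\end{thm}
Theorem~\ref{introthm} follows by taking $\de=10^{-3}$ and, for nontrivial data,
\[
\ep_0\,\ee(\la)=\sup_{\la'>0}\,\min(\la/\la',\la'/\la)^{\de/4}\NN(\la').
\]
This envelope tends to zero at infinity whenever $\NN$ does.

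\subsection{Initial estimates}
\begin{thm}\label{M0}
For normalized data, the smooth solution exists on $\{0\le x^0\le\max(4,|x|/2)\}$. On $\{|x|\ge2t\}$ it satisfies
\[
|h|+|x|\,|\pr h/\pr x^\mu|\les\ep_0\ee(|x|),\qquad\|\pr^{\le3}h(\tau)\|_{L^2(2\le r\le4)}\les\ep_0\ee(t).
\]
On $\{t\le5,\ r\le4\}$, the cone $\CC$ is a smooth graph and $\|h\|_{C^4}+\|\rho\|_{C^4}\les\ep_0\ee(1)$.
\end{thm}
\begin{proof}
Rescale $\{\la/4\le|x|\le4\la\}$ to unit size and cut off the data outside this annulus. The result has norm $O(\ep_0\ee(\la))$ in $H^3\times H^2$, so the reduced system can be solved for unit time. The propagation speed is below $\frac54$. Hence the cutoff does not affect $\{\la\le|x|\le2\la,\ x^0\le|x|/2\}$. These solutions agree on overlaps, and the exterior bounds follow by Sobolev embedding.

On $\{|x|\le100\}$ we use the local theory in $H^{10}\times H^9$, which bounds $h$ in $C^8$. The function $\rho$ solves the Hamilton--Jacobi equation $G|_{\si=0}=0$ with $\rho(0,\cdot)=0$, and it vanishes when $h=0$. The method of characteristics gives its bound.
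\end{proof}

\subsection{Main intermediate results}
Let $\ep=\ep_0^{2/3}$, so that $\ep^2\le\ep_0\ll\ep$. In the next three theorems the data are normalized, $h$ and $\rho$ are smooth up to a time $\tau_*\ge1$, and
\begin{equation}\label{BA}
\HH+\TT+\FF\le\ep.
\end{equation}

\begin{thm}\label{M1}
Under \eqref{BA}, we have $\HH\les\ep_0$.
\end{thm}

\begin{thm}\label{M2}
Under \eqref{BA} and $\HH\les\ep_0$, we have $\TT\les\ep_0$.
\end{thm}

\begin{thm}\label{M3}
Under \eqref{BA} and $\HH+\TT\les\ep_0$, we have $\FF\les\ep_0$.
\end{thm}

\begin{thm}\label{M4}
If \eqref{BA} holds for every $\tau_*$, the solution is future causally geodesically complete.
\end{thm}

Theorems~\ref{M1} and~\ref{M2} are proved in Section~\ref{secmetric}, Theorem~\ref{M3} in Section~\ref{seccone}, and Theorem~\ref{M4} in Section~\ref{secgeo}.

\subsection{Proof of the main theorem}
\paragraph{Step 1. Bootstrap.}
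Our norms degenerate on $\CC$, so we run the argument for two cones at once. By Remark~\ref{normalization}, we may assume that the data of both $\g$ and $\g(2\,\cdot)$ are normalized. The cone of the second solution corresponds to the outgoing null hypersurface $\CC'$ of $\g$ issuing from $\{|x|=2\}$.

Let $X_*$ be the supremum of those $X\ge4$ for which the solution is smooth on $\{0\le x^0\le X\}$, both cones are smooth graphs there, and \eqref{BA} holds for both. By Theorem~\ref{M0}, $X=4$ is admissible. Theorems~\ref{M1}--\ref{M3} give
\begin{equation}\label{improved}
\HH+\TT+\FF\les\ep_0
\end{equation}
for both cones, uniformly in $X<X_*$.

\paragraph{Step 2. Continuation.}
Suppose that $X_*<\infty$. In the coordinates adapted to $\CC'$, the generators of $\CC$ are causal curves starting at $\si=-\frac12$. By Lemma~\ref{causal} they satisfy $d\si/d\tau\le C|\si|$ in the collar, and so they stay in $\{\si\le-\frac12t^{-C}\}$. The radial distance between the cones is therefore bounded below for $x^0<X_*$.

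Every point is thus at a definite distance from one of the two cones. Lemmas~\ref{sphere} and~\ref{transversal} and Theorem~\ref{M0} show that $h$ is small and has bounded first derivatives on $\{0\le x^0<X_*\}$. The solution already exists on $\{|x|\ge2x^0\}$. The continuation criterion, applied on a large truncated cone, extends it smoothly beyond $X_*$.

The norm $\FF$ bounds $\rho$ in $C^2$. The method of characteristics solves the Hamilton--Jacobi equation for a time that depends only on this bound and on the extended metric. So both cones extend beyond $X_*$ as smooth graphs. By \eqref{improved} and continuity, \eqref{BA} holds for a longer time. This is a contradiction, and $X_*=\infty$.

\paragraph{Step 3. Conclusion.}
By \eqref{improved}, Lemmas~\ref{sphere} and~\ref{transversal} hold with $C\ep_0$ in place of $\ep$. With Theorem~\ref{M0} they give \eqref{finalder} and $|h|\les\ep_0\ee(t+|x|)$. In the original scale the last bound reads $|h|\les\ep_0\ee(\la+x^0+|x|)$, with $\la$ as in Remark~\ref{normalization}. Letting $\la\to0$ gives \eqref{final} for $x^0\ge0$.

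The past is treated by replacing $k$ with $-k$. By \eqref{final}, $\{x^0=0\}$ is a Cauchy hypersurface of $(\RRR^{1+3},\g)$. This spacetime is causally geodesically complete by Theorem~\ref{M4}. It has no proper smooth extension, so it is the maximal development. \qed

\section{Consequences of the bootstrap assumption}\label{secboot}
We assume \eqref{BA} for the rest of the paper. In an estimate at time $\tau$, or on the slab starting at $\tau$, a right-hand side proportional to $\ep$, $\ep_0$ or $\HH$ is understood to carry the factor $\ee(t)$. This is consistent with products, since $\ee\le1$ and $\ee$ is comparable to a constant on each slab. Throughout,
\[
(u,\alpha)\quad\text{denotes either}\quad(h,5\de)\quad\text{or}\quad(\hs,\de).
\]
We fix the exponent $p>2$ for which H\"older's inequality reads
\begin{equation}\label{interp}
\|f\|_{L^p(S)}\le\|f\|_{L^2(S)}^{1-\de/2}\|f\|_{L^{5/2}(S)}^{\de/2}.
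\end{equation}
Sobolev embedding on $S$ gives
\begin{equation}\label{sob}
\|f\|_{L^\infty(S)}\les\|\Omega^{\le1}f\|_{L^p(S)},\qquad\|f_1f_2\|_{L^2(S)}\les\|f_1\|_{L^p(S)}\|f_2\|_{H^1(S)}.
\end{equation}

\subsection{Estimates on spheres}
\begin{lem}\label{sphere}
Let $v=\cc\,w$. In the collar,
\[
\|Z^{\le2}v\|_{L^{5/2}(S)}+|Z^{\le1}v|\les\ep.
\]
On $\{|\si|\ge\frac14\}$, we have $|\pr^{\le1}v|\les\ep$, and the $H^3$ norm of $v$ on each slab is $O(\ep)$.
\end{lem}
\begin{proof}
Let $f=Z^{\le2}h$. At each time, $\||\si|^{4\de}\ps f\|_{L^2}+\|Z^{\le1}f\|_{L^2}\les\HH$. Some sphere has $\|f\|_{H^1(S)}\les\HH$, and integration in $\si$ gives $\|f\|_{L^2(S)}\les\HH$ on all spheres. Since $\|f\|_{L^3(S)}^{3/2}\les\|f\|_{L^2(S)}\|f\|_{H^1(S)}^{1/2}$,
\[
\int\Big|\ps\int_S|f|^{5/2}\Big|\,d\si\les\HH\int\|\ps f\|_{L^2(S)}\|f\|_{H^1(S)}^{1/2}\,d\si\les\HH^{5/2}.
\]
The last step is H\"older's inequality with exponents $(2,4,4)$, using $|\si|^{-4\de}\in L^4$. This is the $L^{5/2}$ bound for $h$.

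For $\rho$, the trace theorem gives $\|Y^{\le3}\rho\|_{L^4(S)}\les\FF$. The pointwise bounds follow from \eqref{sob}. Away from $\CC$ the fields $Z$ span all directions, and we use $H^2\subset L^\infty$ at fixed time. The chain rule passes from $w$ to $v$.
\end{proof}

\begin{lem}\label{transversal}
In the collar,
\[
\big\||\si|^{\alpha-\frac12}R^{\le2}\ps u\big\|_\EE\les\ep,\qquad
\|\ps Y^{\le1}u\|_{L^p(S)}+|\ps u|\les\ep|\si|^{-\alpha-2\de}.
\]
In particular $|\ps h|\les\ep|\si|^{-7\de}$, $|\ps\hs|\les\ep|\si|^{-3\de}$, and $\|Z^{\le2}\ps\hs\|_\EE\les\ep$.
\end{lem}
\begin{proof}
For $\beta>0$, Hardy's inequality on either half of $[-\frac12,\frac12]$ states that
\[
\big\||\si|^{\beta-\frac12}f\big\|_{L^2}+\sup|\si|^\beta|f|\les_\beta\big\||\si|^{\beta+\frac12}\ps f\big\|_{L^2}+|f(\pm\tfrac12)|.
\]
Apply it to the $L^2(S)$-valued functions $\ps^2u$, $\ps u$ and $\ps Yu$. Lemma~\ref{sphere} bounds the boundary values. We obtain the first estimate, and $\|\ps Y^{\le1}u\|_{L^2(S)}\les\ep|\si|^{-\alpha-\de}$. Lemma~\ref{sphere} also gives $\|\ps Y^{\le1}u\|_{L^{5/2}(S)}\les\ep|\si|^{-1}$. The second estimate now follows from \eqref{interp} and \eqref{sob}.

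In the last claim, $Y^{\le2}\ps\hs$ and $RY\ps\hs$ are controlled by $\TT$ directly, and $R^{\le2}\ps\hs$ by the first estimate.
\end{proof}

\begin{lem}\label{Glem}
In the collar,
\[
|\Gc|\les\ep|\si|,\qquad|Z\Gc|\les\ep|\si|^{\frac12-4\de},\qquad|\ps\Gc|+\|Z\ps\Gc\|_{L^{5/2}(S)}\les\ep.
\]
\end{lem}
\begin{proof}
By \eqref{eqG}, $|\ps\Gc|\les\ep+\ep|\si|^{-7\de}(|\si|+|\Gc|)$. Since $\Gc=0$ on $\CC$, Gr\"onwall's inequality gives the pointwise bounds for $\Gc$ and $\ps\Gc$, and hence for $R\Gc$.

As $\Gc=\cc\,w$, the previous lemmas give
\[
\|\ps Y^{\le2}\Gc\|_{L^2(S)}\les\|\ps Y^2h\|_{L^2(S)}+\ep|\si|^{-7\de}.
\]
Integrating from $\CC$ yields $\|Y^{\le2}\Gc\|_{L^2(S)}\les\ep|\si|^{1/2-3\de}$. The bound for $Y\Gc$ follows from \eqref{interp}, Lemma~\ref{sphere} and \eqref{sob}.

Finally, apply $Z$ to \eqref{eqG}. We have $|ZG|\,|\pr h|\les\ep$ and $|G\,Z\pr h|\les|Z^{\le2}h|$, so Lemma~\ref{sphere} bounds every term in $L^{5/2}(S)$.
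\end{proof}

\begin{lem}\label{causal}
Let $U$ be a future causal vector in the collar with $U\tau=1$. Then, for some number $c\simeq1$ and a constant $C$,
\[
|U-cL|^2\les C|\si|-U\si.
\]
\end{lem}
\begin{proof}
Use an orthonormal frame for $t^{-2}\g$ close to $D_\mu$. The squared length of $\ell^\sharp$ is $G=O(|\si|)$. Hence $\ell^\sharp=a(1,v)+O(|\si|)$ with $|v|=1$ and $a\simeq1$. Also $U=a'(1,v')$ with $|v'|\le1$ and $a'\simeq1$. Then $U\si=-aa'(1-v\cdot v')+O(|\si|)$ and $|v-v'|^2\le2(1-v\cdot v')$. Take $c=a'/a$.
\end{proof}

\subsection{Estimates on dyadic shells}
For dyadic $\la\le\frac14$, define the averaged norms
\[
|f|_{q,\la}:=\la^{-1/q}\|f\|_{L^q([\tau,\tau+1]\times\AAA_\la)}.
\]
In the variable $\si/\la$ the domain is fixed, and the fields $Z$ span all directions uniformly. The Gagliardo--Nirenberg inequality, in all variables or in $\si$ alone, gives
\begin{equation}\label{GN}
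|Zf|_{4,\la}^2\les|f|_{\infty,\la}|Z^{\le2}f|_{2,\la},\qquad|Rf|_{4,\la}^2\les|f|_{\infty,\la}|R^{\le2}f|_{2,\la}.
\end{equation}

\begin{df}
We assign an \emph{index} to each derivative of order at most three of a quantity $v=\cc\,w$, such as $h$, $\hs$ or $\Gc$. Four derivatives of $\Gc$ receive a better index.
\[
\begin{array}{c|cccc|cccc}
&Z^iv&\ps Z^iv&\ps^2Z^iv&\ps^3v&\Gc&Z\Gc&Z^2\Gc&\ps^2\Gc\\ \hline
\text{index}&0&i/4&1&2&-1&-1/2&-1/4&1/4
\end{array}
\]
Derivatives of $G$ have the same indices as those of $\Gc$.

A \emph{monomial} is a product of $\cc$ and such derivatives, of total order at most four. Its index is the sum of the indices of its factors. Factors of order zero are allowed. A factor is \emph{small} if it is a derivative of some $\cc\,w$.
\end{df}

\begin{lem}\label{monomial}
Let $M$ be a monomial of index $\iota$. Put $K=\ep^2$ if $M$ has two small factors, or $K=\HH$ if one of its factors is a derivative of $h$. Then $|M|_{2,\la}\les K\la^{-\iota-28\de}$. Consequently,
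\[
\|M\|_\BB\les K\ \text{ if }\iota\le\tfrac14,\qquad
\big\||\si|^{\frac12}M\big\|_\BB\les K\ \text{ if }\iota\le\tfrac34,\qquad
\big\||\si|^{\frac32}M\big\|_\BB\les K\ \text{ if }\iota\le\tfrac74.
\]
\end{lem}
\begin{proof}
We claim that a small factor $f$ of order $j$ and index $\iota$ satisfies
\begin{equation}\label{factor}
|f|_{q,\la}\les\ep\la^{-\iota-7j\de},\qquad q=\infty,\infty,4,2\ \text{ for }\ j=0,1,2,3.
\end{equation}
For derivatives of $w$ of order at most one, this is contained in Lemmas~\ref{sphere} and~\ref{transversal}. For order three it follows from the definitions of $\HH$ and $\FF$, since $\rho$ is independent of $\si$. For order two, apply the first inequality in \eqref{GN} to $Zw$ and $\ps h$, and the second to $\ps h$. The bounds for $h$ use only $\HH$, and so hold with $\HH$ in place of $\ep$.

Distributing the derivatives in $\ps^jZ^i$ over several factors does not increase the total index. The chain rule therefore gives \eqref{factor} for every $\cc\,w$.

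The improved bounds for $\Gc$ and $Z\Gc$ are in Lemma~\ref{Glem}. The one for $Z^2\Gc$ follows from \eqref{GN}. The one for $\ps^2\Gc$ follows by applying $\ps$ to \eqref{eqG}, whose right-hand side is $\Th+\cc\,G\,\pr h$. Since $G_0=1-r^2$, the derivatives of $G$ satisfy \eqref{factor} without the factor $\ep$.

In a monomial, the numbers $1/q$ add up to at most $\frac12$, and H\"older's inequality gives the first assertion. The others follow by summing over $\la$, because $28\de<\frac14$.
\end{proof}

After integration in time, $\Gc$ and its $Z$ derivatives vanish almost linearly on $\CC$. This uses the fact that the leading term of \eqref{eqG} involves only $\hs$.

\begin{lem}\label{Gtop}
The function
\[
m(\tau):=\sup_{0<|\si|\le1/2}|\si|^{\de-1}\Big(\|Z^{\le2}\Gc\|_{L^p(S)}+\|Z^{\le1}\Gc\|_{L^\infty(S)}\Big)
\]
satisfies $\|m\|_{L^2([\tau,\tau+1])}\les\ep$.
\end{lem}
\begin{proof}
Apply $Y^{\le2}$ to \eqref{eqG}. The first three terms give expressions bounded by $|Y^3\hs|+|Y^4\rho|+|Y^{\le2}w|$. The last term gives monomials of index at most $-\frac14$. Hence $|\ps Y^{\le2}\Gc|_{2,\la}\les\ep$. Integrating from $\CC$ and summing over shells, we get
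\[
\Big\|\sup_{|\si|\le2\la}\|Y^{\le2}\Gc\|_{L^2(S)}\Big\|_{L^2([\tau,\tau+1])}\les\ep\la.
\]
By \eqref{interp} and Lemma~\ref{sphere}, the same norm with $L^p(S)$ is $O(\ep\la^{1-\de/2})$. Multiply by $\la^{\de-1}$ and sum over $\la$. The derivatives that contain $R$ are $O(\ep|\si|)$ in $L^{5/2}(S)$ by Lemma~\ref{Glem}. The $L^\infty$ bound follows from \eqref{sob}.
\end{proof}

\subsection{Nonlinear error estimates}
All norms in this subsection are taken over the collar. The source norm that corresponds to $\DD_\alpha$ is
\[
\mathcal S_\alpha[F]:=\big\||\si|^{\frac12+\alpha+\de}\ps YF\big\|_\BB+\big\||\si|^{\frac32+\alpha}\ps^2F\big\|_\BB.
\]

\begin{prop}[Lower-order terms]\label{errlow}
We have $\|Z^{\le2}F\|_\BB+\mathcal S_0[F]\les K$ in the following cases:
\begin{itemize}
\item $F=\Th\Th$ or $F=\cc\,G\,\ps h\,\ps h$, with $K=\ep^2$;
\item $F=(\cc+\Th)Y^{\le1}h$ or $F=\cc\,(Y^{\le1}G)\,\ps h$, with $K=\HH$.
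\end{itemize}
Moreover, $\mathcal S_0[h\cdot P\Pi]\les\HH$.
\end{prop}
\begin{proof}
By the product rule, the derivatives of $F$ are sums of monomials with the following upper bounds on their indices.
\[
\begin{array}{c|ccc}
F&Z^{\le2}F&\ps YF&\ps^2F\\ \hline
\Th\Th,\ \ (\cc+\Th)Y^{\le1}h&0&1/2&1\\
\cc\,G\,\ps h\,\ps h&0&1/2&1\\
\cc\,(Y^{\le1}G)\,\ps h&0&3/4&3/2\\
h\cdot P\Pi&&1/4&1
\end{array}
\]
The largest entries come from $Y^2G\,\ps^2h$ and $YG\,\ps^3h$. In the last row no factor of order four occurs, because $P\Pi=\cc+\Th+\Th\Th+\cc\,Y^3\rho$ and $\ps\rho=0$. Now apply Lemma~\ref{monomial}.
\end{proof}

\begin{prop}[Commutators]\label{errcomm}
For a differential operator $\mathsf X$, put
\[
\mathrm{Err}[\mathsf X,u]:=|\mathsf X(\Th\,\ps u)|+|[\mathsf X,\Pc]u|.
\]
Then
\begin{align}
\|\mathrm{Err}[Z^{\le2},h]\|_{\BB^{3\de}}+\|Z^{\le1}\Pc h\|_{\BB^{3\de}}+\|\mathrm{Err}[Y^2,\hs]\|_\BB&\les\ep^2,\label{err0}\\
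\big\||\si|^{\frac12+\alpha+\de}\mathrm{Err}[\ps Y,u]\big\|_\BB+\big\||\si|^{\frac32+\alpha}\mathrm{Err}[\ps^2,u]\big\|_\BB&\les\ep^2.\label{err12}
\end{align}
\end{prop}
\begin{proof}
By \eqref{Pdec},
\[
\Pc=\Gc\,\ps^2+\cc\,w\,Y\ps+\cc\,w\,Y^2+\Th\,\ps+\Th\,Y.
\]
All the expressions are sums of monomials with two small factors. Apart from $\Gc\,\ps^2u$, each term contains at most one $\ps$ before $\mathsf X$ is applied, and that derivative falls on $u$.

\paragraph{Step 1. The operators $Z^{\le2}$ and $Y^2$.}
A monomial with at most one $\ps$ has index at most $\frac14$, unless it is $\Th\,\ps Z^2u$. For $u=h$ this term is $O(\ep^2)$ in $\BB^{3\de}$. For $u=\hs$ it is $\Th\,\ps Y^2\hs$, which is $O(\ep^2)$ in $\BB$.

The remaining terms are $Z^i\Gc\,\ps^2Z^ju$ with $i+j\le2$ and $j\le1$. By \eqref{sob}, their $L^2$ norm at time $\tau$ is at most
\[
Cm(\tau)\big\||\si|^{1-\de}\ps^2Z^{\le1}u(\tau)\big\|_{L^2}\les\ep\,m(\tau).
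\]
Lemma~\ref{Gtop} gives \eqref{err0}.

\paragraph{Step 2. The operator $\ps Y$.}
A monomial with at most two $\ps$ has index at most $\frac12$, unless both fall on the same factor. The terms left to estimate, including those from $\Gc\,\ps^2$, are
\[
(\Th,\ps\Gc)\,\ps^2Y^{\le1}u,\qquad(Y\Th,Y\ps\Gc)\,\ps^2u,\qquad Y\Gc\,\ps^3u.
\]
By Lemmas~\ref{sphere} and~\ref{Glem}, the first coefficient is $O(\ep)$ pointwise and the second is $O(\ep)$ in $L^p(S)$. By \eqref{sob}, both terms contribute at most
\[
C\ep\big\||\si|^{\frac12+\alpha+\de}\ps^2Y^{\le1}u\big\|_\EE\les\ep^2.
\]
For the third term, use $|\si|^{\frac12+\alpha+\de}|Y\Gc|\le m(\tau)|\si|^{\frac32+\alpha}$.

\paragraph{Step 3. The operator $\ps^2$.}
A monomial with at most three $\ps$ has index at most $\frac54$, unless all three fall on the same factor. The term $\ps^2\Gc\,\ps^2u$ also has index $\frac54$. This leaves $(\Th,\ps\Gc)\,\ps^3u$, which contributes at most $C\ep\DD_\alpha[u]$.
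\end{proof}

\begin{prop}[The weak null term]\label{errnull}
For $F=\cc\,\ps\hs\,\ps\hs$, we have $\|Z^{\le2}F\|_{\BB^{3\de}}+\mathcal S_{5\de}[F]\les\ep^2$.
\end{prop}
\begin{proof}
Put $f=\ps\hs$. Lemma~\ref{transversal} gives $|f|\les\ep|\si|^{-3\de}$. We list the terms that Lemma~\ref{monomial} does not cover.

In $Z^{\le2}F$ they are $f\,Z^2f$ and $Zf\,Zf$. By \eqref{GN},
\[
|f\,Z^2f|_{2,\la}+|Zf\,Zf|_{2,\la}\les|f|_{\infty,\la}|Z^{\le2}f|_{2,\la}\les\ep^2\la^{-\frac12-3\de},
\]
which is the required bound in $\BB^{3\de}$.

In $\ps YF$ they are $f\,\ps Y^{\le1}f$ and $Yf\,\ps f$, with bounded coefficients. By \eqref{sob} and Lemma~\ref{transversal}, their $L^2(S)$ norms are at most $C\ep|\si|^{-3\de}\|\ps^2Y^{\le1}\hs\|_{L^2(S)}$. The weight $|\si|^{\frac12+6\de}$ in $\mathcal S_{5\de}$ compensates this loss, since $\DD_\de[\hs]$ has the weight $|\si|^{\frac12+2\de}$.

In $\ps^2F$ they are $f\,\ps^2f$ and $\ps f\,\ps f$. By \eqref{GN}, their averaged $L^2$ norms are at most
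\[
C\la^{-2}|f|_{\infty,\la}|R^{\le2}f|_{2,\la}\les\ep^2\la^{-2-4\de}.
\]
With the weight $|\si|^{\frac32+5\de}$, the shell $\AAA_\la$ contributes $O(\ep^2\la^\de)$, which is summable.
\end{proof}

\section{Linear estimates}\label{seclin}
We repeatedly use the following consequence of the definition of an envelope. If $E'+\de E+b\le f$ on $[0,\tau_*]$ with $b\ge0$, then
\begin{equation}\label{gronwall}
\sup_\tau\ee(t)^{-2}E(\tau)\les\ee(1)^{-2}|E(0)|+\sup_\tau\ee(t)^{-2}\int_\tau^{\tau+1}|f|.
\end{equation}
If $E\ge0$, the same bound holds for $\ee(t)^{-2}\int_\tau^{\tau+1}b$. We write $\II[\phi]:=\ee(1)^{-1}\|\pr\phi(0)\|_{L^2}$.

\subsection{The unweighted estimate}
For a vector field $X$ and a function $\phi$, define the current
\[
J^\alpha[X]:=A^{\alpha\beta}\pr_\beta\phi\,X\phi-\tfrac12X^\alpha A(d\phi,d\phi).
\]
Divergences are taken with respect to $d\tau\,dy$. Then
\begin{equation}\label{divJ}
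\sdiv J[X]=\pr_\alpha(A^{\alpha\beta}\pr_\beta\phi)\,X\phi+K[X],\qquad
K[X]:=-\tfrac12\big(\mathcal L_XA+(\sdiv X)A\big)(d\phi,d\phi).
\end{equation}
In the collar, write $X=X^\si\ps+\bar X$ with $\bar X\si=0$. By \eqref{Adec},
\begin{equation}\label{Jsigma}
J^\si[X]=(G\phi_\si+L\phi)\bar X\phi+\tfrac12X^\si\big(G\phi_\si^2-Q^{ab}Y_a\phi Y_b\phi\big).
\end{equation}

Section~\ref{secboot} gives $|\pr\Gc|+|Z^{\le1}\check A|+|\check B|\les\ep$ and $|\pr\check A|\les\ep|\si|^{-1/4}$. In \eqref{Adec}, every coefficient other than $G$ multiplies at least one $Y\phi$. Hence, for any fixed smooth vector field $V=\cc_0\pr$,
\begin{equation}\label{pert}
\big|\pr_\alpha(\check A^{\alpha\beta}\pr_\beta\phi)-\Pc\phi\big|\les\ep\big(|\pr\phi|+|\si|^{-\frac14}|Z\phi|\big),\qquad
|\check K[V]|\les\ep|\pr\phi|\big(|\pr\phi|+|\si|^{-\frac14}|Z\phi|\big).
\end{equation}

We use the ghost weights $\varpi_\la=1+\vartheta\arctan(\si/\la)$, where $\vartheta>0$ is a small absolute constant. They satisfy $\varpi_\la\simeq1$ and $0\le|\si|\varpi_\la'\le\vartheta$, and $\varpi_\la'\gtrsim\la^{-1}$ on $\AAA_\la$.

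\begin{prop}\label{unweighted}
If $\phi$ is smooth and supported in $\{r\le\frac72\}$, then
\[
\|\pr\phi\|_\EE+\|Z^{\le1}\phi\|_{\BB^{-1/2}}\les\II[\phi]+\|P\phi\|_\BB.
\]
\end{prop}
\begin{proof}
Let $M$ be the left-hand side, and put $\mathsf e=\frac12(|n\phi|^2+|\pr_y\phi|^2)$. In the flat case, $-J^\tau[n]=\mathsf e$ and $\sdiv J[n]=P_0\phi\,n\phi+\mathsf e$. In general, $-J^\tau[n]=(1+O(\ep))\mathsf e$, and \eqref{pert} gives
\[
\sdiv J[n]=P\phi\,n\phi+\mathsf e+O(\ep)|\pr\phi|\big(|\pr\phi|+|\si|^{-\frac14}|Z\phi|\big).
\]
By \eqref{Jsigma}, \eqref{P0} and $|G|\les|\si|$,
\begin{equation}\label{flux}
J^\si[n]\ge\tfrac13|Y\phi|^2-C|\si||\pr\phi|^2.
\end{equation}
Outside the collar this inequality is trivial.

Integrate $\sdiv(\varpi_\la J[n])$ in $y$. For small $\vartheta$, the energy $E=-\int\varpi_\la J^\tau[n]\,dy$ satisfies
\[
E'+\tfrac12E+\tfrac13\int\varpi_\la'|Y\phi|^2\,dy\les\int|\pr\phi|\big(|P\phi|+\ep|\si|^{-\frac14}|Z\phi|\big)dy.
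\]
Summing over shells gives $\||\si|^{-1/4}Z\phi\|_\BB\les M$. Apply \eqref{gronwall} and take the supremum over $\la$. This bounds $\|\pr\phi\|_\EE^2+\|Y\phi\|_{\BB^{-1/2}}^2$ by $C(\II[\phi]^2+M\|P\phi\|_\BB+\ep M^2)$. The rest of $M$ is bounded by $\|\pr\phi\|_\EE$, using the Poincar\'e and trace inequalities for $\phi$ itself. We conclude by absorption.
\end{proof}

\subsection{The weighted estimate}
We first modify the lower-order part of $P$. With $\vphi=t\phi$, define
\[
\widetilde P\phi:=t^{-1}\Big(\pr_\alpha(A^{\alpha\beta}\pr_\beta\vphi)-2\vphi-\zeta(\si)(Y_aL^a)\,\ps\vphi\Big).
\]
In the flat case $Y_aL^a=0$ and $\widetilde P\phi=t^{-1}(-n^2+3n+\Delta_y-2)(t\phi)=P_0\phi$. In general $Y_aL^a=O(\ep)$, and the bounds leading to \eqref{pert} give
\begin{equation}\label{Ptilde}
|(\widetilde P-P)\phi|\les\ep\big(|\pr\phi|+|\si|^{-\frac14}|Z^{\le1}\phi|\big).
\end{equation}
Proposition~\ref{unweighted} therefore holds for $\widetilde P$ as well.

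By Lemma~\ref{Glem}, the hypersurfaces $\{\si=c\}$ with $c>0$ are spacelike, and future causal curves cross them inward. So a solution whose data and source are supported in $\{\si\le c\}$ is supported there too.

\begin{lem}\label{thin}
Let $0<\ka\le\frac18$, and let $F$ be smooth and supported in $\{|\si|\le2\ka\}$. The solution of $\widetilde P\phi=F$ with zero initial data satisfies
\[
\|Z^{\le1}\phi\|_\EE+\big\||\si|^{\frac12}\pr\phi\big\|_\EE\les\ka^{\frac12}\|F\|_\BB.
\]
\end{lem}
\begin{proof}
The solution is supported in $\{\si\le2\ka\}$, and we work there. All currents in this proof are those of $\vphi=t\phi$. Put
\[
N:=L+\tfrac12G\ps,\qquad X:=\pr_\tau+\zeta\check N+10\ka\,n,\qquad\JJ:=J[X]-\vphi^2X,
\]
and
\[
\dd:=|Z^{\le1}\vphi|^2+(|\si|+\ka)|\pr\vphi|^2.
\]
Note that $|\check N\vphi|\les\ep|Z\vphi|$ and $A(d\vphi,d\vphi)=2\vphi_\si N\vphi+Q^{ab}Y_a\vphi Y_b\vphi$. On $\{|\si|\le\frac14\}$,
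\[
X=N+\si V+10\ka\,n,\qquad V:=-\pr_\tau+\tfrac12(1+r)\ps.
\]
On $\{\si\le-\frac14\}$ we have $\dd\simeq|\pr^{\le1}\vphi|^2$, and all the quadratic forms below differ from their flat values by $O(\ep)\dd$. So the perturbations need to be examined only on $\{|\si|\le\frac14\}$.

\paragraph{Step 1. The energy density.}
In the flat case,
\[
-\JJ^\tau=\tfrac12\big(|\pr_\tau\vphi|^2+|\pr_y\vphi|^2-|y\cdot\pr_y\vphi|^2\big)+5\ka\big(|n\vphi|^2+|\pr_y\vphi|^2\big)+(1+10\ka)\vphi^2.
\]
This is comparable to $\dd$, since $1-r^2+10\ka\simeq|\si|+\ka$ for $\si\le2\ka$. In general,
\[
-J^\tau[N]=-Q^{\tau b}Y_b\vphi\,N\vphi+\tfrac12L^\tau Q^{ab}Y_a\vphi Y_b\vphi,
\]
which differs from its flat value by $O(\ep)|Z\vphi|^2$. The contribution of $\si V+10\ka n$ changes by $O(\ep)(|\si|+\ka)|\pr\vphi|^2$. Hence $-\JJ^\tau\simeq\dd$.

\paragraph{Step 2. The flux.}
By \eqref{Jsigma},
\[
J^\si[N]=(N\vphi)^2-\tfrac14GQ^{ab}Y_a\vphi Y_b\vphi,\qquad|J^\si[V]|\les\dd,\qquad|\check J^\si[V]|\les\ep\,\dd.
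\]
Using \eqref{flux} and $n\si<0$ for the part $10\ka n$, we obtain
\[
\JJ^\si\ge\mathbf 1_{\{|\si|\le1/4\}}(N\vphi)^2-C|\si|\,\dd.
\]

\paragraph{Step 3. The divergence.}
We have $[N,\ps]=-(\ps L^a)Y_a-\frac12(\ps G)\ps$ and $\sdiv N=Y_aL^a+\frac12\ps G+G/r$. The $\ps$ component of $[N,Y_a]$ is $-\frac12Y_aG$. Thus \eqref{divJ} gives
\[
K[N]=-\Big(Y_aL^a+\frac Gr\Big)\vphi_\si N\vphi+(\ps L^a)Y_a\vphi\,N\vphi+\tfrac12Q^{ab}(Y_aG)\vphi_\si Y_b\vphi+W^{ab}Y_a\vphi Y_b\vphi,
\]
where $W$ is built from $Q$, $NQ$, $Y^{\le1}L$ and $\sdiv N$, so that $\check W=O(\ep)$.

The term $(Y_aL^a)\vphi_\si N\vphi$ is not bounded by $\dd$. It is cancelled, up to $O(\ep)\dd$, by the last term in the definition of $\widetilde P$. The term containing $Y_aG$ is $O(m(\tau))\dd$, with $m$ as in Lemma~\ref{Gtop}. Next, $K[\si V]=\si K[V]+J^\si[V]$ differs from its flat value by $O(\ep)\dd$, by \eqref{pert} and Step~2. The flat values of $K[N]$ and $K[\si V]$ add up to that of $K[\pr_\tau]$, which is zero. Finally, $\sdiv(\zeta\check N)=O(\ep)$. Altogether,
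\begin{align*}
|\sdiv\JJ-tF\,X\vphi|\les{}&(\ep+m(\tau))\,\dd+\ep\,\mathbf 1_{\{|\si|\le1/4\}}|\si|^{-\frac12}(N\vphi)^2\\
&+\ka\big(|\pr^{\le1}\vphi|^2+|\si|^{-\frac12}|Z\vphi|^2\big),
\end{align*}
where the last line comes from $10\ka n$.

\paragraph{Step 4. Integration.}
Let
\[
M:=\|t^{-1}\dd^{1/2}\|_\EE+\|\mathbf 1_{\{|\si|\le1/4\}}t^{-1}N\vphi\|_{\BB^{-1/2}},\qquad E:=-t^{-2}\int\varpi_\la\JJ^\tau dy.
\]
The factor $t^{-2}$ provides damping. For small $\vartheta$, Steps~1 and~2 give
\[
E'+E+t^{-2}\int_{|\si|\le1/4}\varpi_\la'(N\vphi)^2\,dy\les t^{-2}\int|\sdiv\JJ|\,dy.
\]
On the support of $F$ we have $|X\vphi|\les|N\vphi|+\ka^{1/2}\dd^{1/2}$. So the $\BB$ norm of $t^{-1}X\vphi$ on that set is $O(\ka^{1/2}M)$. The last line in Step~3 contributes $O(\ka\|F\|_\BB^2)$, by Proposition~\ref{unweighted} for $\widetilde P$. Applying \eqref{gronwall} for every $\la$, we find
\[
M^2\les\ka^{\frac12}\|F\|_\BB M+\ep M^2+\ka\|F\|_\BB^2.
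\]
Hence $M\les\ka^{1/2}\|F\|_\BB$.
\end{proof}

\begin{prop}\label{weighted}
Let $0<a<\frac12$, with $\ep$ small in terms of $a$. If $\phi$ is smooth and supported in $\{r\le\frac72\}$, then
\[
\|\pr\phi\|_{\EE^a}+\|Z^{\le1}\phi\|_{\BB^{a-1/2}}+\|Z^{\le1}\phi\|_\EE\les_a\II[\phi]+\|P\phi\|_{\BB^a}.
\]
\end{prop}
\begin{proof}
By \eqref{Ptilde} and absorption, it suffices to prove this for $\widetilde P$. Use a smooth partition of unity to write $F:=\widetilde P\phi=F_*+\sum_\ka F_\ka$. Here $\ka\le\frac18$ is dyadic, $F_\ka$ is supported in $\{\ka/2\le|\si|\le2\ka\}$, and $F_*$ is supported in $\{|\si|\ge\frac18\}$. Then $\|F_\ka\|_\BB\les\ka^{-a}\|F\|_{\BB^a}$.

Let $\phi_\ka$ solve $\widetilde P\phi_\ka=F_\ka$ with zero data, and let $\phi_*$ solve $\widetilde P\phi_*=F_*$ with the data of $\phi$. Proposition~\ref{unweighted} shows that $\phi=\phi_*+\sum\phi_\ka$ in the energy norm, and it gives the required bound for $\phi_*$. For $\phi_\ka$ we use the better of Proposition~\ref{unweighted} and Lemma~\ref{thin} on each shell:
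\[
\|\mathbf 1_{\AAA_\la}\pr\phi_\ka\|_\EE+\la^{-\frac12}\|\mathbf 1_{\AAA_\la}Z^{\le1}\phi_\ka\|_\BB\les\min\big(1,(\ka/\la)^{\frac12}\big)\ka^{-a}\|F\|_{\BB^a}.
\]
Since $0<a<\frac12$, the sum over $\ka$ is $O(\la^{-a}\|F\|_{\BB^a})$. Lemma~\ref{thin} also gives $\|Z^{\le1}\phi_\ka\|_\EE\les\ka^{1/2-a}\|F\|_{\BB^a}$, which is summable.
\end{proof}

\subsection{Estimates for transversal derivatives}
\begin{lem}\label{blue}
Let $j\in\{1,2\}$ and $j-\frac12+\de\le\beta\le2$. If $\phi$ is smooth in the collar and $(P-2j\ps)\phi=F$, then
\[
\big\||\si|^\beta\ps\phi\big\|_\EE\les\II[\phi]+\big\||\si|^\beta F\big\|_\BB+\big\||\si|^{\beta-\frac12}Y\phi\big\|_\EE+\big\||\si|^{\beta+1}\ps\phi\big\|_\EE,
\]
with all norms taken over the collar.
\end{lem}
\begin{proof}
Put $f=\ps\phi$ and $\varpi=\zeta(\si)|\si|^{2\beta}$. Multiply the equation by $\varpi f$ and integrate with respect to $d\si\,d\om$. By \eqref{Pdec}, the quantity $E=\int\varpi(L^\tau f^2+fQ^{\tau b}Y_b\phi)$ satisfies
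\begin{align*}
E'&+\int\Big(-\tfrac12\ps(\varpi G)+\varpi(B^\si-Y_aL^a-2j)\Big)f^2\\
&=\int\varpi f\big(F+(Y_aQ^{ab}-B^b)Y_b\phi\big)-\tfrac12\int\ps(\varpi Q^{ab})Y_a\phi Y_b\phi.
\end{align*}
Both $G/\si$ and $\ps G$ equal $-2+O(|\si|+\ep)$. The quantities $B^\si$, $Y_aL^a$ and $L^\tau-1$ are $O(|\si|+\ep)$. The coefficient of $f^2$ is therefore at least
\[
(2\beta+1-2j-C\ep)\varpi-C|\si|^{2\beta+1}\ge\tfrac32\de\,\varpi-C|\si|^{2\beta+2}.
\]
Since $RQ$ is bounded, $|\ps(\varpi Q)|\les|\si|^{2\beta-1}$. Young's inequality gives
\[
E'+\de E\les\int\Big(|\si|^{2\beta}F^2+|\si|^{2\beta-1}|Y\phi|^2+|\si|^{2\beta+2}f^2\Big).
\]
Also $\int\varpi f^2\les E+C\int\varpi|Y\phi|^2$. Now \eqref{gronwall} proves the estimate on $\{|\si|\le\frac14\}$. On the rest of the collar it is trivial.
\end{proof}

\begin{prop}\label{Dest}
Suppose that $Pu=\Th\,\ps u+F$ in the collar. Then
\[
\DD_\alpha[u]\les\ep_0+\mathcal S_\alpha[F]+\big\||\si|^\alpha\ps Y^2u\big\|_\EE+\big\||\si|^{\frac12}\ps Z^{\le2}u\big\|_\EE+\|Z^{\le3}u\|_\BB.
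\]
\end{prop}
\begin{proof}
By \eqref{P0},
\begin{align*}
\ps YP_0u&=(P_0-2\ps)\ps Yu+\cc_0\,\ps Z^{\le2}u+\cc_0\,Z^{\le3}u,\\
\ps^2P_0u&=(P_0-4\ps)\ps^2u+\cc_0\,\ps^2Z^{\le1}u+\cc_0\,\ps Z^{\le2}u+\cc_0\,Z^{\le2}u.
\end{align*}
With the weights $|\si|^{1/2}$ and $|\si|^{3/2}$ respectively, the terms with coefficient $\cc_0$ are controlled by the last two norms in the statement. The terms coming from $\Pc$ and from $\Th\,\ps u$ are $O(\ep^2)$ by \eqref{err12}. The initial data are $O(\ep_0)$ by Theorem~\ref{M0}.

Apply Lemma~\ref{blue} first to $\phi=\ps Yu$, with $j=1$ and $\beta=\frac12+\alpha+\de$. Its term $|\si|^{\beta-1/2}Y\phi$ is bounded by $|\si|^\alpha|\ps Y^2u|$. Then apply it to $\phi=\ps^2u$, with $j=2$ and $\beta=\frac32+\alpha$. Now $|\si|^{\beta-1/2}Y\phi=|\si|^{1+\alpha}\ps^2Yu$ is controlled by the first application. In both cases $|\si|^{\beta+1}|\ps\phi|\les|\si|^{1/2}|\ps Z^{\le2}u|$.
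\end{proof}

\section{\texorpdfstring{Metric estimates (Theorems~\ref{M1} and~\ref{M2})}{Metric estimates}}\label{secmetric}

\subsection{\texorpdfstring{Proof of Theorem~\ref{M1}}{The full metric}}
Let $Z^I$ be a product of at most two of the scaling, rotation and boost fields. By \eqref{flatcomm} and $P_0h=Ph-\Pc h$,
\[
PZ^Ih=\cc_0\,Z^{\le2}(Ph)-[Z^I,\Pc]h+\cc_0\,Z^{\le1}\Pc h.
\]
In the collar, insert \eqref{eqh} and use Propositions~\ref{errlow}--\ref{errnull}. Outside the collar, $Ph=\cc\,\pr h\,\pr h$. There every term has at least two small factors, each of order at most three, and total order at most four. Such terms are $O(\ep^2)$ in $\BB$ by Lemma~\ref{sphere} and the embedding $H^1\subset L^4$ on a slab. Thus
\[
\|PZ^Ih\|_{\BB^{3\de}}\les\ep^2.
\]

Let $\zeta_1(r)$ be a cutoff equal to $1$ for $r\le3$ and to $0$ for $r\ge\frac72$. Theorem~\ref{M0} bounds the initial data, the commutator $[P,\zeta_1]Z^Ih$, and the part of $\HH$ in $\{r\ge3\}$ by $C\ep_0$. Proposition~\ref{weighted}, with $a=3\de$ and $\phi=\zeta_1Z^Ih$, gives
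\begin{equation}\label{Hfirst}
\|\pr Z^{\le2}h\|_{\EE^{3\de}}+\|Z^{\le3}h\|_{\BB^{3\de-1/2}}+\|Z^{\le3}h\|_\EE\les\ep_0.
\end{equation}

Now apply Proposition~\ref{Dest} to \eqref{eqh} with $\alpha=5\de$. The source is $O(\ep^2)$ in $\mathcal S_{5\de}$ by Propositions~\ref{errlow} and~\ref{errnull}. The other terms are controlled by \eqref{Hfirst}, since $5\de>3\de$. Hence $\DD_{5\de}[h]\les\ep_0$. \qed

\subsection{\texorpdfstring{Proof of Theorem~\ref{M2}}{The tangential components}}
The bounds for $h$ in Lemmas~\ref{sphere} and~\ref{transversal} use only $\HH$, so they now hold with $\ep_0$ in place of $\ep$. Also, $|\ps^jY^i\Pi|\les1+|Y^{\le i+1}\rho|$ for $i+j\le3$, and the right-hand side is independent of $\si$. The product rule for $\hs=h\cdot\Pi$ then gives
\begin{align}
\|\ps Y^{\le1}\hs\|_\EE+\|Y^{\le2}\hs\|_{\BB^{-1/2}}+\big\||\si|^{\frac12}\ps Z^{\le2}\hs\big\|_\EE+\|Z^{\le3}\hs\|_\BB&\les\ep_0,\label{hslow}\\
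\|\ps(h\cdot Y^2\Pi)\|_\EE+\|Y(h\cdot Y^2\Pi)\|_{\BB^{-1/2}}&\les\ep_0.\label{corr}
\end{align}

\paragraph{Step 1. The renormalized equation.}
Let $Y^I$ be a product of two fields $Y$. Applying it to \eqref{eqhs} produces five derivatives of $\rho$ through $h\cdot P\Pi$. We remove them by setting
\[
\psi:=Y^I\hs-h\cdot Y^I\Pi.
\]
Since $Y$ commutes with $P_0$,
\[
P\psi=Y^I(P\hs-h\cdot P\Pi)-[Y^I,\Pc]\hs+\Big\{Y^I(h\cdot P\Pi)-P(h\cdot Y^I\Pi)\Big\}.
\]
The first two terms are $O(\HH+\ep^2)$ in $\BB$, by \eqref{eqhs}, Proposition~\ref{errlow} and \eqref{err0}. The expression in braces is a sum of terms of the forms
\[
Y^2h\cdot P\Pi,\qquad Yh\cdot YP\Pi,\qquad h\cdot[Y^I,P]\Pi,\qquad Ph\cdot Y^I\Pi,\qquad A(dh,dY^I\Pi).
\]
Recall that $Ph=\cc\,\pr h\,\pr h$ and that $\Pi$ depends only on $(y,\rho,Y\rho)$. Each of these terms is thus a sum of monomials of index zero with a factor that is a derivative of $h$. By Lemma~\ref{monomial}, $\|P\psi\|_\BB\les\ep_0$.

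\paragraph{Step 2. The energy estimate.}
The function $\psi$ is a sum of terms $Y^2h\cdot\Pi$ and $Yh\cdot Y\Pi$. On $\{\frac14\le|\si|\le\frac12\}$ it follows that $\pr^{\le1}\psi$ is $O(\HH)$ in $\EE$. So Proposition~\ref{unweighted}, applied to $\zeta\psi$, gives
\[
\|\ps\psi\|_\EE+\|Y\psi\|_{\BB^{-1/2}}\les\ep_0.
\]
Together with \eqref{hslow} and \eqref{corr}, this yields
\begin{equation}\label{Tfirst}
\|\ps Y^{\le2}\hs\|_\EE+\|Y^{\le3}\hs\|_{\BB^{-1/2}}\les\ep_0.
\end{equation}

\paragraph{Step 3. Transversal derivatives.}
Apply Proposition~\ref{Dest} to \eqref{eqhs} with $\alpha=\de$. The source is controlled by Proposition~\ref{errlow}, and the other terms by \eqref{hslow} and \eqref{Tfirst}. Hence $\DD_\de[\hs]\les\ep_0$. \qed

\section{\texorpdfstring{Estimates for the light cone (Theorem~\ref{M3})}{Estimates for the light cone}}\label{seccone}
In this section all quantities are restricted to $\CC$. Letting $\la\to0$ in the $\BB^{-1/2}$ norm in $\TT$, and using Lemma~\ref{sphere} for $h$, we have
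\begin{equation}\label{traces}
\|\hs\|_{(3)}+\|h\|_{(2)}\les\ep_0,\qquad|Y^{\le1}h|\les\ep_0.
\end{equation}
Since $\CC$ is three-dimensional, $\|\cdot\|_{(2)}$ and $\|\cdot\|_{(3)}$ are algebra norms, and $|Y^{\le2}\rho|\les\ep$. The product rule gives
\begin{equation}\label{traces2}
\|(Yh)(T_a,T_b)\|_{(2)}+\|(Y^3h)(T_a,T_b)\|_{(0)}\les\ep_0.
\end{equation}

\paragraph{Step 1. The eikonal equation.}
By \eqref{ell}, the equation $G=0$ reads
\[
2(\pr_\tau\rho+\rho)=(\g^{\mu\nu}-\m^{\mu\nu})\ell_\mu\ell_\nu-(\pr_\tau\rho+\rho)^2+(1+\rho)^{-2}|\nabs\rho|^2.
\]
The last two terms are $O(\ep^2)$ in $\|\cdot\|_{(3)}$. Apply $Y^{\le3}$ to the first term on the right. The only term with three derivatives of $h$ is $-(Y^3h)(L,L)$, because $\ell^\sharp=L$ on $\CC$. It is controlled by \eqref{traces2}. The other terms are bounded by $|Y^{\le2}h|+\ep_0|Y^{\le4}\rho|$. Integrating also in $\tau$ from $\rho(0,\cdot)=0$, we obtain
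\begin{equation}\label{rho1}
\|\pr_\tau\rho+\rho\|_{(3)}+\|\rho\|_{(0)}\les\ep_0.
\end{equation}
Put $\Lambda:=\ep_0+\|\rho\|_{(3)}$. Then $\|w\|_{(2)}+\|\pr_\tau\rho\|_{(3)}\les\Lambda$. By \eqref{eqG} and \eqref{traces},
\begin{equation}\label{Gcone}
\|\ps G+2\|_{(2)}\les\Lambda.
\end{equation}

\paragraph{Step 2. The Raychaudhuri equation.}
The generator of $\CC$ is $L=t^2\nabla\si$, where $\nabla$ is the connection of $\g$. Let $\chi$ be the null second fundamental form with respect to $L$, and $\widehat\chi$ its trace-free part. Since $\g(\nabla\si,\nabla\si)=t^{-2}G$ vanishes on $\CC$, we have
\begin{equation}\label{kappa}
\nabla_LL=\varkappa L,\qquad\varkappa=2L^\tau+\tfrac12\ps G,\qquad P\si=\tr\chi+\ps G.
\end{equation}
By \eqref{Gcone}, $\|\varkappa-1\|_{(2)}\les\Lambda$. Moreover,
\[
t^{-2}\chi(Y_a,Y_b)=T_a^\mu T_b^\nu\Big(t^2\frac{\pr^2\si}{\pr x^\mu\pr x^\nu}-L^\beta\Gamma_{\beta\mu\nu}\Big).
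\]
The first term is $\cc+\cc\,Y^2\rho$. The second is a sum of terms $\cc\,(Yh)(T_c,T_d)$, since $L$, $T_a$ and $T_b$ are tangent to $\CC$. In the flat case $\tr\chi=2$ and $\widehat\chi=0$. So \eqref{traces2} gives, for $\xi:=\tr\chi-2$,
\[
\|\xi\|_{(2)}\les\ep,\qquad\big\||\widehat\chi|^2\big\|_{(2)}\les\ep^2.
\]

The Raychaudhuri equation $L\tr\chi=\varkappa\tr\chi-\frac12(\tr\chi)^2-|\widehat\chi|^2$ becomes
\[
L\xi+\xi=2(\varkappa-1)+(\varkappa-1)\xi-\tfrac12\xi^2-|\widehat\chi|^2.
\]
Dividing by $L^\tau=1+\cc\,w$, we get
\[
\pr_\tau\xi+v\cdot\nabs\xi+\xi=f,\qquad v=\cc\,w,\qquad\|f\|_{(2)}\les\Lambda.
\]
By Lemma~\ref{sphere} and \eqref{sob},
\[
|\nabs v|\les\ep,\qquad\|[\Omega^{\le2},v\cdot\nabs]\xi\|_{L^2(S)}\les\ep\|\xi\|_{H^2(S)}.
\]
Hence $E=\|\Omega^{\le2}\xi\|_{L^2(S)}^2$ satisfies $E'+E\les\|f\|_{H^2(S)}^2$. Theorem~\ref{M0} and \eqref{gronwall} give $\|\Omega^{\le2}\xi\|_{(0)}\les\Lambda$.

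\paragraph{Step 3. The elliptic estimate.}
By Step~2, \eqref{Gcone} and \eqref{kappa}, we have $\|\Omega^{\le2}P\si\|_{(0)}\les\Lambda$. On the other hand, $\si=|x|/t-1-\rho$ in the collar, so on $\CC$
\[
P\si=-\frac{\Des\rho}{(1+\rho)^2}+\pr_\tau^2\rho-\pr_\tau\rho+\frac2{1+\rho}-2(1+\rho)+\cc\,h+\cc\,h\,Y^2\rho.
\]
The sum of all terms on the right except the first is $O(\Lambda)$ in $\|\cdot\|_{(2)}$. Elliptic regularity on $\SSS^2$ gives $\|\Omega^{\le4}\rho\|_{(0)}\les\Lambda$. The fourth derivatives that contain $\pr_\tau$ were bounded in Step~1. By interpolation and \eqref{rho1},
\[
\FF\les\ep_0+\|\rho\|_{(3)}\les\ep_0+\|\rho\|_{(0)}^{1/4}\FF^{3/4}\les\ep_0+\ep_0^{1/4}\FF^{3/4}.
\]
Therefore $\FF\les\ep_0$. \qed

\section{\texorpdfstring{Geodesic completeness (Theorem~\ref{M4})}{Geodesic completeness}}\label{secgeo}
As in \cite[Section~8.1]{Shen26}, we show that the energy of a causal geodesic grows at most like a small power of $t$.

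Let $\gamma$ be a future inextendible causal geodesic with affine parameter $\varsigma$. Since $h$ is uniformly small, $t\to\infty$ along $\gamma$, and
\[
E:=-\g_{0\mu}\frac{dx^\mu}{d\varsigma}\simeq\frac{dt}{d\varsigma}.
\]
The vector $U=d\gamma/d\tau$ has the bounded components $U^\mu=dx^\mu/dt$. The geodesic equation gives
\[
\frac{dE}{d\varsigma}=-\frac12\frac{\pr h_{\mu\nu}}{\pr x^0}\frac{dx^\mu}{d\varsigma}\frac{dx^\nu}{d\varsigma},\qquad\text{so that}\qquad
\Big|\frac{d\log E}{d\tau}\Big|\les|(D_0h)(U,U)|.
\]
For $|\si|\ge\frac14$ the right-hand side is $O(\ep)$, by Lemma~\ref{sphere} and Theorem~\ref{M0}. For $|\si|\le\frac14$ we have $D_0=\ell_0\ps+\cc\,Y$, and $(\ps h)(L,L)=O(\ep)$ by \eqref{piLL}. Lemma~\ref{causal} then yields
\[
|(D_0h)(U,U)|\les\ep+|\ps h|\,|U-cL|\les\ep+\ep^{-1}|\ps h|^2\Big(C|\si|-\frac{d\si}{d\tau}\Big),
\]
where the last bracket is nonnegative in the collar.

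Fix an interval $[\tau_0,\tau_1]$. By Lemma~\ref{transversal} and smoothness, there is a finite $M$ such that, along this part of $\gamma$ and for $|\si|\le\frac14$,
\[
|\ps h|^2\les\ep^2W(\si),\qquad W(\si):=\zeta(\si)\min\big(|\si|^{-14\de},M\big).
\]
Both $\sup|\si|W$ and $\int W\,d\si$ are bounded independently of $M$. Since $W(\si)\,d\si/d\tau$ is the derivative of a bounded function of $\si$,
\[
\log\frac{E(\tau_1)}{E(\tau_0)}\les\ep\int_{\tau_0}^{\tau_1}\Big(1+W(\si)\Big(C|\si|-\frac{d\si}{d\tau}\Big)\Big)d\tau\les\ep(1+\tau_1-\tau_0).
\]
Thus $E\le C_\gamma t^{C\ep}$. For $C\ep<1$, the affine length $\int d\varsigma\simeq\int E^{-1}dt$ is infinite. \qed

\end{document}
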